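\documentclass[11pt]{amsart}
\usepackage{a4wide}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{introthm}{Theorem}
\newtheorem{introcor}{Corollary}
\theoremstyle{definition}
\newtheorem{defin}[thm]{Definition}
\newtheorem{introdefin}{Definition}
\numberwithin{equation}{section}

\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\CM}{CM}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Ball}{\mathbb{B}}
\newcommand{\HM}{\mathcal{H}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\Lk}{\mathcal{L}}
\newcommand{\Q}{\mathcal{Q}}
\newcommand{\Odd}{\mathcal{O}}
\newcommand{\qf}{\mathfrak{q}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\eps}{\varepsilon}

\title[Menger curvature and Sobolev Riemannian metrics]
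{A metric characterization of Sobolev Riemannian manifolds\\ by integral Menger curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The Menger-like curvature of $m+2$ points depends only on their mutual distances, so the associated energies $\E_p^l$ are defined on every metric space. Let $p>ml$ and let $X$ be a compact length space of finite $m$-dimensional measure which is the support of an $m$-cycle modulo~$2$. We prove that $\E_p^l(X)<\infty$ if and only if $X$ is a closed Riemannian manifold whose metric tensor is of class $W^{s,p/2}$, where $s=2-2m(l-1)/p$. For $l=1$ this describes $W^{2,q}$ metrics, $q>m/2$, in terms of distances alone, and is an integral counterpart of the theorem of Berestovskii and Nikolaev. We assume no ambient space, manifold structure, doubling condition or lower density bound, and the size of the charts is controlled by the energy. The first step is a Reifenberg theorem with a one-sided hypothesis. It answers a question of David and Vellis: a topological submanifold of $\R^n$ with small $\beta$-numbers is Reifenberg flat.
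\end{abstract}

\maketitle

\section*{Introduction}

Any three points of a metric space $(X,d)$ can be placed isometrically in the plane. If $A$ is the area of the resulting triangle, their Menger curvature is
\[
  \mathbf{c}(x_0,x_1,x_2)=\frac{4A}{d(x_0,x_1)\,d(x_1,x_2)\,d(x_2,x_0)}\,.
\]
This notion belongs to Menger's program of building differential geometry from the distances within finite sets of points. Menger~\cite{Men} characterized the subsets of $\R^m$ in this way, and Wald~\cite{Wald} recovered the Gauss curvature of a surface from quadruples of points. The program was carried out for \emph{bounded} curvature by Berestovskii and Nikolaev (see~\cite{BN}). They showed that a locally compact length space with locally extendable geodesics and two-sided curvature bounds is a Riemannian manifold, with metric tensor in $W^{2,q}$ for all $q<\infty$.

\emph{Integrals} of discrete curvatures have been studied mostly for subsets of $\R^n$. Square integrability of $\mathbf{c}$ implies rectifiability, by the theorem of David and L\'eger~\cite{Leg}, which Hahlomaa~\cite{Hah} extended to metric spaces. Higher powers make curves and surfaces embedded and $C^{1,\alpha}$, as shown by Strzelecki, Szuma\'nska and von der Mosel~\cite{SSM,SM}. In arbitrary dimension Kolasi\'nski~\cite{Kol}, modifying a curvature of Lerman and Whitehouse~\cite{LW}, considered for $1\le l\le m+2$ the quantities
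\[
  \K(x_0,\dots,x_{m+1})=\frac{V(x_0,\dots,x_{m+1})}{\diam(x_0,\dots,x_{m+1})^{m+2}}\,,\qquad
  \K_l(x_0,\dots,x_{l-1})=\sup_{x_l,\dots,x_{m+1}\in X}\K(x_0,\dots,x_{m+1})\,,
\]
\[
  \E_p^l(X)=\int_{X^l}\K_l^p\ d\HM^m\cdots d\HM^m\,,
\]
where $V$ is the volume of the simplex. He proved that a compact set in $\R^n$ with finite energy for some $p>ml$ is a $C^{1,1-ml/p}$ submanifold, provided that it is lower Ahlfors regular and its bilateral flatness numbers $\theta$ are dominated by the Jones numbers $\beta$. The submanifolds of finite energy were then identified in~\cite{BK,KSM1} as the local graphs of $W^{2-m(l-1)/p,\,p}$ functions, and isotopy finiteness was proved in~\cite{KSM2}. Recently David and Vellis~\cite{DV} verified the condition $\theta\lesssim\beta$ for linearly locally contractible manifolds, and asked whether the contractibility assumption can be dropped.

In this paper we remove the ambient space. The volume of a simplex is given by the Cayley--Menger determinant (see Section~\ref{sec:cm}),
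\[
  V(x_0,\dots,x_{m+1})=\frac{|\CM(x_0,\dots,x_{m+1})|^{1/2}}{(m+1)!}\,,
\]
and we take this as the definition of $V$ in an arbitrary metric space. We put $\K=0$ if all the points coincide. Our main result, Theorem~\ref{thm:main} below, says that finite energy then characterizes Riemannian manifolds of a precise Sobolev class. Throughout, $m\ge2$.

Deleting part of a space can only lower the energy, so some hypothesis has to exclude holes. Ours is purely topological. We write $H^m_c$ for \v{C}ech cohomology with compact supports and coefficients in $\Z_2$.

\begin{introdefin}
A non-empty metric space $X$ with compact closed balls is an \emph{$m$-cycle} if there is a linear map $\zeta:H^m_c(X)\to\Z_2$ which is non-zero on the image of $H^m_c(U)$ for every non-empty open set $U\subseteq X$.
\end{introdefin}

In other words, $X$ is the support of a homology class. Topological $m$-manifolds without boundary are examples. So are singular spaces such as closed pseudomanifolds, or several manifolds glued at a point.

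We say that $X$ is \emph{$\eps$-flat} in the ball $\Ball(x,r)$ if there is a map $F:\Ball(x,r)\to\R^m$ which changes distances by at most $\eps r$ and whose image contains $\Ball(F(x),(1-\eps)r)$. This is the bilateral condition in the intrinsic Reifenberg theorem of Cheeger and Colding~\cite[Appendix~1]{CC}. On a cycle it follows from a one-sided condition.

\begin{introthm}\label{thm:reif}
For every $\eps>0$ there is $\delta=\delta(m,\eps)>0$ with the following property. If $X$ is an $m$-cycle and $\K(T)\le\delta/\diam T$ for all $T\in X^{m+2}$ with $0<\diam T\le R$, then $X$ is $\eps$-flat in every ball of radius at most $R/2$.
\end{introthm}

For a closed set $\Sigma\subseteq\R^n$ and $x\in\Sigma$ let $B$ be the closed ball of radius $r$ about $x$, and put
\[
  \beta(x,r)=\frac1r\inf_P\sup_{y\in\Sigma\cap B}\dist(y,P)\,,\qquad
  \theta(x,r)=\frac1r\inf_P d_{\HM}(\Sigma\cap B,P\cap B)\,.
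\]
Here $P$ runs over the $m$-planes through $x$, and $d_{\HM}$ is the larger of the two one-sided deviations. The next statement answers both questions on $\beta$- and $\theta$-numbers in~\cite[Section~1]{DV}, where the case of curves was settled.

\begin{introcor}\label{cor:DV}
There is $\delta_m>0$ such that if a closed set $\Sigma\subseteq\R^n$ is an $m$-cycle and $\beta(x,r)\le\delta_m$ for all $x\in\Sigma$ and $r<R$, then
\[
  \forall x\in\Sigma\ \ \forall r<R\qquad
  \theta(x,r)\le\big(1+\tfrac12\beta(x,r)^2\big)\,\beta(x,r)\,.
\]
\end{introcor}

We now turn to the energies. We fix $l\in\{1,\dots,m+2\}$ and $p>ml$, and set
\[
  \lambda=p-ml\,,\qquad q=\frac p2\,,\qquad s=2-\frac{2m(l-1)}p\,.
\]
An integral bound gives no direct information about the parts of $X$ which have little measure. The proof of Theorem~\ref{thm:reif} is robust enough to show that there are no such parts.

\begin{introthm}\label{thm:ahl}
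Let $X$ be a compact $m$-cycle with $\HM^m(X)<\infty$ and $\E_p^l(X)\le E$, where $0<E<\infty$. For every $\eps>0$ there is $c_\eps=c(m,l,p,\eps)>0$ such that for all $x\in X$ and $r\le c_\eps E^{-1/\lambda}$
\[
  \HM^m(\Ball(x,r))\ge c(m)\,r^m\qquad\text{and}\qquad X\text{ is $\eps$-flat in }\Ball(x,r)\,.
\]
\end{introthm}

If $l=1$ then $s=2$ and $W^{s,q}$ is the usual Sobolev space. For $0<s<2$ we let $W^{s,q}$ be the Besov space $B^s_{q,q}$, which is the Sobolev--Slobodeckij space unless $s=1$. Since $s-m/q=2(1-ml/p)>0$, its elements are H\"older continuous.

\begin{introthm}\label{thm:charts}
Let $X$ be as in Theorem~\ref{thm:ahl}, and put $R_0=c(m,l,p)E^{-1/\lambda}$. For each $x\in X$ there are a $2$-bilipschitz homeomorphism $u$ of a neighbourhood of $\Ball(x,R_0/2)$ onto $\Ball(0,R_0)\subseteq\R^m$ with $u(x)=0$, and a Riemannian metric $g$ on $\Ball(0,R_0)$, such that
\[
  \tfrac12\Id\le g\le2\,\Id\,,\qquad \|g(R_0\,\cdot)\|_{W^{s,q}(\Ball(0,1))}\le C(m,l,p)\,,
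\]
\[
  \text{and}\qquad\frac{|u(y)-u(z)|_{g(u(y))}}{d(y,z)}\to1\quad\text{uniformly as }d(y,z)\to0\,.
\]
\end{introthm}

This regularity is exactly right. We call a length space an \emph{$m$-dimensional Riemannian manifold of class $W^{s,q}$} if it is locally isometric to balls of $\R^m$ equipped with positive definite metric tensors of class $W^{s,q}$.

\begin{introthm}\label{thm:main}
For a compact length space $X$ the following are equivalent:
\begin{enumerate}
\item[(i)] $X$ is an $m$-cycle, $\HM^m(X)<\infty$ and $\E_p^l(X)<\infty$;
\item[(ii)] $X$ is a closed $m$-dimensional Riemannian manifold of class $W^{s,q}$.
\end{enumerate}
\end{introthm}

In particular, for $q>m/2$ the class $W^{2,q}$ is described by the single condition $\K_1\in L^{2q}$. This is the class of metrics produced by $L^q$ curvature bounds in the convergence theory of Riemannian manifolds~\cite{And}. Compared with the Gauss maps of the submanifolds in~\cite{BK,KSM1}, the metric has twice as many derivatives and half the integrability, because $\K^2$ plays the role of the Riemann tensor.

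The uniformity in Theorem~\ref{thm:charts} gives a finiteness theorem without any non-collapsing assumption.

\begin{introcor}\label{cor:finite}
Every space as in Theorem~\ref{thm:ahl} has a natural differentiable structure. Those with $\E_p^l(X)\le E$ and $\HM^m(X)\le V_0$ fall into finitely many diffeomorphism types.
\end{introcor}

These results fail for $p<ml$. If two flat tori are glued at a point $o$, then $\K_l\le C/\max_id(x_i,o)$, so the energy is finite. We do not treat the exponent $p=ml$.

The idea of enlarging a linked ball until the energy forbids it comes from~\cite{SM,Kol}. There the process starts from tangent cones and uses spheres in the ambient space, and in~\cite{Kol} it also uses an a priori density bound. We use instead the volume enclosed by Lipschitz images of $X$ in $\R^{m+1}$, which is insensitive to sets of small measure. The gluing of approximate charts is in the spirit of~\cite{CC} and~\cite{FIKLN}, where bilateral flatness is assumed and errors are measured uniformly. Here the errors vary from point to point and are known only on suitably chosen nets.

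\subsection*{Organization of the paper}
Section~\ref{sec:prelim} contains the algebra of Cayley--Menger determinants and the facts about degree that we need. In Section~\ref{sec:reif} we prove the growth lemma, Theorem~\ref{thm:reif} and Corollary~\ref{cor:DV}. Theorem~\ref{thm:ahl} is proved in Section~\ref{sec:ahl} and Theorem~\ref{thm:charts} in Section~\ref{sec:charts}. In Section~\ref{sec:converse} we estimate the energy of a Riemannian manifold and deduce Theorem~\ref{thm:main} and Corollary~\ref{cor:finite}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Notation}
We write $\Ball(x,r)$ for open balls, $\mu=\HM^m$, $\HM^m_\infty$ for the Hausdorff content, and $|A|$ for the outer Lebesgue measure of a subset of a Euclidean space. The constants $C,c>0$ may change from line to line. Unless indicated otherwise they depend only on $m$, and from Section~\ref{sec:ahl} on also on $l$ and $p$.

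A \emph{$t$-isometry} is a map that changes distances by at most $t$. We shall use the following extension rule. If a real function $h$ on a subset $A$ of a metric space satisfies $|h(y)-h(z)|\le Ld(y,z)+t$, then
\begin{equation}\label{eq:ext}
  y\mapsto\inf_{z\in A}\big(h(z)+Ld(y,z)\big)
\end{equation}
is $L$-Lipschitz and differs from $h$ by at most $t$ on $A$.

\subsection{Cayley--Menger determinants}\label{sec:cm}
Given points $x_0,\dots,x_k$ we set
\[
  \langle y,z\rangle=\tfrac12\big(d(x_0,y)^2+d(x_0,z)^2-d(y,z)^2\big)\,,\qquad
  \CM(x_0,\dots,x_k)=\det\big(\langle x_i,x_j\rangle\big)_{i,j=1}^k\,,
\]
and $\CM(x_0)=1$. This is a homogeneous polynomial of degree $k$ in the squared distances, invariant under permutations of the points. It vanishes if two points coincide.

Suppose that the matrix $\Gamma=(\langle x_i,x_j\rangle)$ of $\sigma=(x_0,\dots,x_k)$ is invertible, and let $\sigma'=(x_0,\dots,x_{k-1})$. We define
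\[
  f(y)=\big(\langle y,x_i\rangle\big)_{i=1}^k\,,\qquad \qf(a,b)=a\cdot\Gamma^{-1}b\,,\qquad v(y)=\big(\Gamma^{-1}f(y)\big)_k\,,
\]
\[
  S(y,z)=\langle y,z\rangle-\qf(f(y),f(z))\,.
\]
Then $S(x_i,\cdot)=0$ and $v(x_k)=1$. Writing $\qf(a)=\qf(a,a)$ we have
\begin{gather}
  d(y,z)^2=\qf(f(y)-f(z))+S(y,y)+S(z,z)-2S(y,z)\,,\qquad \CM(\sigma,y)=\CM(\sigma)S(y,y)\,,\label{eq:schur}\\
  \begin{split}
  \CM(\sigma',y,z)={}&\CM(\sigma)\big[v(z)^2S(y,y)+v(y)^2S(z,z)-2v(y)v(z)S(y,z)\big]\\
  &+\CM(\sigma')\big[S(y,y)S(z,z)-S(y,z)^2\big]\,.
  \end{split}\label{eq:facet}
\end{gather}
To see~\eqref{eq:facet}, note that the matrix of $(\sigma',y,z)$ is the $\qf$-Gram matrix of $k+1$ vectors in $\R^k$, which is singular, plus the values of $S$ in the last $2\times2$ block. Then expand in that block.

\begin{lem}\label{lem:ramsey}
For $t\in(0,1)$ there is an integer $N=N(m,t)$ such that any $N$ points with mutual distances in $[t,2]$ contain an $(m+2)$-tuple $T$ with $\CM(T)\ge c\,t^{2m+2}$.
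\end{lem}

\begin{proof}
An equilateral $(m+2)$-tuple with side $a$ has $\CM=(m+2)2^{-m-1}a^{2m+2}$. At least half of this value remains if all distances lie in $[a,(1+c)a]$. Cover $[t,2]$ by finitely many such intervals, colour the pairs of points accordingly, and apply Ramsey's theorem.
\end{proof}

The second half of the next proof is a version of an argument of Menger (see~\cite[Chapter~IV]{Blu}).

\begin{lem}\label{lem:exact}
Let $Y$ be a compact metric space with $\HM^m(Y)>0$ and $\CM=0$ on $Y^{m+2}$. Then $Y$ is isometric to a subset of $\R^m$.
\end{lem}

\begin{proof}
Let $Y'$ be the set of points all of whose neighbourhoods have positive measure. Its complement is null. Let $k$ be the least integer such that $\CM$ vanishes on $(Y')^{k+2}$. Then $1\le k\le m$, and there is $\sigma\in(Y')^{k+1}$ with $\CM(\sigma)\neq0$. For $y,z\in Y'$ we get $S(y,y)=0$ from~\eqref{eq:schur}, and then~\eqref{eq:facet} gives
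\[
  S(y,z)\big(2\CM(\sigma)v(y)v(z)+\CM(\sigma')S(y,z)\big)=0\,.
\]
The second factor is non-zero when $y$ and $z$ lie in a small neighbourhood $O$ of $x_k$ in $Y'$. Hence $d(y,z)^2=\qf(f(y)-f(z))$ on $O$. As $\HM^m(O)>0$, it follows that $k=m$ and $|f(O)|>0$. By Steinhaus's theorem $f(O)-f(O)$ is a neighbourhood of $0$, so the non-degenerate form $\qf$ is positive definite. Thus $Y$ contains a set $A$ isometric to $m+3$ points of $\R^m$ in general position. We identify $A$ with these points.

Take a new simplex $\sigma\subseteq A$ with $m+1$ vertices. By~\eqref{eq:schur} there is a map $F:Y\to\R^m$, equal to the identity on $A$, such that
\[
  e(y,z):=d(y,z)^2-|F(y)-F(z)|^2
\]
vanishes whenever $z\in\sigma$. We must show that $e\equiv0$.

Suppose that $e(y,\cdot)$ and $e(z,\cdot)$ vanish at $m$ points of $A$, and let $h$ be the signed distance from the hyperplane which they span. The determinant of these points together with $y,z$ is a positive multiple of $h(Fy)^2h(Fz)^2-(h(Fy)h(Fz)-e(y,z)/2)^2$. Therefore
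\begin{equation}\label{eq:reflect}
  e(y,z)=0\qquad\text{or}\qquad e(y,z)=4h(Fy)h(Fz)\,.
\end{equation}
If $e(y,\cdot)$ and $e(z,\cdot)$ vanish at $m+2$ points of $A$, then $e(y,z)=0$. Indeed, \eqref{eq:reflect} applies to three distinct hyperplanes through a common $(m-2)$-plane. As a hyperplane turns about that plane through an angle $\varphi$, the product $h(Fy)h(Fz)$ has the form $b(\cos(2\varphi-\varphi_0)+b')$. So it takes a non-zero value at most twice modulo $\pi$.

Now fix $y$, and suppose that $e(y,a)\ne0$ for some $a\in A$. Apply~\eqref{eq:reflect} to all the facets of $\sigma$. It shows that the barycentric coordinates of $a$ are $e(y,a)$ times numbers depending only on $y$. They add up to $1$, so there is at most one such $a$. Hence $e(y,\cdot)$ vanishes at $m+2$ points of $A$. The previous paragraph gives first $e(y,\cdot)=0$ on $A$, and then $e\equiv0$.
\end{proof}

\begin{lem}\label{lem:stab}
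For $b,\eps\in(0,1)$ there is $\eta=\eta(m,b,\eps)>0$ with the following property. Let $\diam Y\le1$ and $|\CM|\le\eta$ on $Y^{m+2}$. Suppose that the $\eta$-neighbourhood of the image of some $1$-Lipschitz map $Y\to\R^m$ has measure at least $b$. Then $Y$ admits an $\eps$-isometry into $\R^m$.
\end{lem}

\begin{proof}
Take counterexamples $Y_j$ with $\eta_j\to0$. By Lemma~\ref{lem:ramsey}, for each $t$ and all large $j$, the $t$-separated subsets of $Y_j$ have fewer than $N(m,t)$ points. So a subsequence converges in the Gromov--Hausdorff sense to a compact space $Y$, and $\CM=0$ on $Y^{m+2}$. After translations, a subsequence of the maps converges to a $1$-Lipschitz map on $Y$ whose image has measure at least $b$. By Lemma~\ref{lem:exact} the space $Y$ embeds isometrically in $\R^m$, which is a contradiction.
\end{proof}

\subsection{Degree and winding numbers}
Let $(X,\zeta)$ be an $m$-cycle. For a relatively compact open set $U$, a continuous map $f:\overline U\to\R^m$ and $a\notin f(\partial U)$, the degree $\deg(f,U,a)\in\Z_2$ is the value of $\zeta$ on the pull-back of the generator of $H^m_c$ of a small ball about $a$. It is locally constant in $a$ and vanishes outside $f(U)$. It has the usual properties of additivity, excision and homotopy invariance. We let $\Odd(f,U)$ be the open set on which it equals $1$.

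Let $\Phi:X\to\R^{m+1}$ be continuous and constant outside a compact set. For $b\notin\Phi(X)$ the winding number $w(\Phi,b)\in\Z_2$ is the value of $\zeta$ on the pull-back of the generator of $H^m(S^m)$ by $(\Phi-b)/|\Phi-b|$. It is locally constant in $b$, vanishes on the unbounded component, and is invariant under homotopies avoiding $b$. We put $W(\Phi)=\{b:w(\Phi,b)=1\}$.

We need two further facts. First, let $\Phi=\chi\cdot(f,1)$ with $\chi\ge0$ of compact support. Then
\begin{equation}\label{eq:ray}
  w\big(\Phi,(ta,t)\big)=\deg\big(f,\{\chi>t\},a\big)\qquad\text{for }t>0,\ a\notin f(\{\chi=t\})\,.
\end{equation}
This is seen by localizing at the direction $(a,1)$. In the affine chart of the upper hemisphere the map to $S^m$ is $a+\frac{\chi}{\chi-t}(f-a)$.

Second, for every continuous $\psi:\R^{m+1}\to\R^{m+1}$,
\begin{equation}\label{eq:product}
  W(\psi\circ\Phi)\subseteq\psi(K)\,,\qquad\text{where }K=W(\Phi)\cup\Phi(X)\,.
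\end{equation}
Indeed, $K$ is compact. By Alexander duality, $H^m(K)$ is generated by the classes of the radial projections from points outside $K$. So $\zeta\circ\Phi^*$ vanishes on $H^m(K)$. If $b\notin\psi(K)$, the class defining $w(\psi\circ\Phi,b)$ comes from $H^m(K)$.

\section{One-sided flatness -- the proof of Theorem~\ref{thm:reif}}\label{sec:reif}

\subsection{The growth lemma}
In this section $X$ is an $m$-cycle.

\begin{defin}
A \emph{test map} for $\Ball(x,r)$ is a $1$-Lipschitz map $\Phi:X\to\R^{m+1}$ with $|\Phi|\le r$ which vanishes outside $\Ball(x,r)$. We set
\[
  \Lk(x,r)=r^{-m-1}\sup\big\{|W(\Phi)|:\Phi\text{ is a test map for }\Ball(x,r)\big\}\,.
\]
\end{defin}

Clearly
\begin{equation}\label{eq:mono}
  \Lk(x,r)\ge(r'/r)^{m+1}\Lk(x',r')\qquad\text{if }\Ball(x',r')\subseteq\Ball(x,r)\text{ and }r'\le r\,.
\end{equation}
Let $\pi:\R^{m+1}\to\R^m$ be the projection along the last coordinate, which we call vertical. A vertical line that misses $\Phi(X)$ also misses $W(\Phi)$. Hence a test map satisfies
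\begin{equation}\label{eq:iso}
  |W(\Phi)|\le2r\,\big|\pi\Phi(\Ball(x,r))\big|\le Cr\,\HM^m_\infty(\Ball(x,r))\,.
\end{equation}

The point of the next lemma is that $c_0$ does not depend on $b$.

\begin{lem}\label{lem:growth}
There is $c_0=c_0(m)>0$, and for each $b>0$ there is $\eps=\eps(m,b)>0$, with the following property. Suppose that $\Lk(x,r)\ge b$ and that $\Ball(x,6r)$ is a disjoint union $G\cup Z$ with $\HM^m_\infty(Z)\le\eps r^m$. Let $F:X\to\R^m$ be a $2m$-Lipschitz map which is an $\eps r$-isometry on $G$. Then
\[
  \Lk(x,6r)\ge c_0\,.
\]
If $Z=\emptyset$, then also $\deg(F,\Ball(x,6r),F(x))=1$.
\end{lem}

\begin{proof}
Let $r=1$, and take a test map $\Phi$ for $\Ball(x,1)$ with $|W(\Phi)|\ge b/2$. By~\eqref{eq:iso}, for small $\eps$ there is a point $x_0\in G\cap\Ball(x,1)$. If $Z=\emptyset$ we take $x_0=x$. We may assume that $F(x_0)=0$. The map
\[
  \Psi(a)=\min\{1,(4-|a|)_+\}\cdot(a,1)
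\]
sends $\R^m$ onto the boundary of the convex set $\Delta=\{(a,t):0<t<1,\ |a|<t(4-t)\}$. Put
\[
  \Phi_0(y)=\min\{1,(10-2d(x_0,y))_+\}\,\Psi(F(y))\,.
\]
This map is $C$-Lipschitz, bounded by $C$, and zero outside $\Ball(x,6)$. It equals $\Psi\circ F$ on $G$. In particular
\begin{equation}\label{eq:image}
  \Phi_0(X)\subseteq\partial\Delta\cup\Phi_0(Z)\,,\qquad\HM^m_\infty(\Phi_0(Z))\le C\eps\,.
\end{equation}

We first show that $\Phi$ almost factors through $\Phi_0$. We claim that
\[
  |\Phi(y)-\Phi(z)|\le C|\Phi_0(y)-\Phi_0(z)|+\eps\qquad\text{for }y,z\in X\setminus Z\,.
\]
We may assume that $\Phi(y)\neq0$. Then $y\in G$, $|F(y)|\le5/2$ and $\Phi_0(y)=(F(y),1)$. If $z\in G$ and $|F(z)|\le3$, the claim holds because $F$ is an $\eps$-isometry. Otherwise $\Phi_0(z)\in\Psi(\{|a|\ge3\})$, so $|\Phi_0(y)-\Phi_0(z)|\ge c$ and the claim is trivial. Formula~\eqref{eq:ext}, applied to each coordinate, now gives a $C$-Lipschitz map $\psi:\R^{m+1}\to\R^{m+1}$ with $|\psi\circ\Phi_0-\Phi|\le C\eps$ on $X\setminus Z$.

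Consider the union of the segments $[\Phi(y),\psi\Phi_0(y)]$. The set $G$ is covered by $C\eps^{-m}$ sets of diameter $C\eps$, and each of them contributes a set of diameter $C\eps$. The set $Z$ is covered by sets of diameters $\rho_i$ with $\sum\rho_i^m\le C\eps$, and each of them contributes a volume of at most $C\rho_i^m$. The points outside $\Ball(x,6)$ contribute a single segment. So the union has measure at most $C\eps$. Off this union the winding numbers of $\Phi$ and $\psi\circ\Phi_0$ agree. By~\eqref{eq:product} and~\eqref{eq:image},
\[
  b/2\le|W(\Phi)|\le|W(\psi\circ\Phi_0)|+C\eps\le C|W(\Phi_0)|+C\eps\,.
\]

Write $W=W(\Phi_0)$. From each point outside $\overline\Delta$ there is a vertical ray that avoids $\overline\Delta$. So~\eqref{eq:image} gives $|W\setminus\Delta|\le C\eps$, and $|W\cap\Delta|\ge cb$ for small $\eps$. A segment joining $W\cap\Delta$ to $\Delta\setminus W$ must meet $\Phi_0(Z)$. The pairs in $\Delta\times\Delta$ whose segment meets a given ball of radius $\rho$ have measure at most $C\rho^m$. Therefore
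\[
  |W\cap\Delta|\cdot|\Delta\setminus W|\le C\eps\,,
\]
and $|W|\ge|\Delta|/2$ for small $\eps$. Since $\Phi_0/C$ is a test map for $\Ball(x,6)$, the first assertion follows. If $Z=\emptyset$ then $W=\Delta$. The second assertion follows from~\eqref{eq:ray} at the point $(0,1/2)$ and excision.
\end{proof}

\begin{cor}\label{cor:growth}
For $b,\eps>0$ there is $\eta=\eta(m,b,\eps)>0$ with the following property. Suppose that $\Lk(x,r)\ge b$ and that $\Ball(x,6r)$ is a disjoint union $G\cup Z$, where
\[
  \HM^m_\infty(Z)\le\eta r^m\qquad\text{and}\qquad|\CM|\le\eta r^{2m+2}\ \text{ on }G^{m+2}\,.
\]
Then $\Lk(x,6r)\ge c_0$. If $Z=\emptyset$, then $X$ is $\eps$-flat in $\Ball(x,6r)$.
\end{cor}

\begin{proof}
By~\eqref{eq:iso}, some test map satisfies $|\pi\Phi(G)|\ge(b/4-C\eta)r^m$. Lemma~\ref{lem:stab} and~\eqref{eq:ext} give a $\sqrt m$-Lipschitz map $F:X\to\R^m$ which is an $\eps'r$-isometry on $G$, with $\eps'$ as small as we wish. Apply Lemma~\ref{lem:growth}. If $Z=\emptyset$, then $F(\partial\Ball(x,6r))$ avoids $\Ball(F(x),(6-\eps')r)$. So the degree is $1$ on this ball, and the ball is covered by $F$.
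\end{proof}

\subsection{Finding a first ball}
To start the growth we use a Federer--Fleming projection in a nerve. Related arguments bound the Nagata dimension by the Assouad dimension~\cite{LR}.

\begin{lem}\label{lem:first}
There are $\delta,b>0$, depending only on $m$, such that if $X$ satisfies the hypothesis of Theorem~\ref{thm:reif} with this $\delta$, then every non-empty open set $U$ contains arbitrarily small balls with $\Lk(x,r)\ge b$.
\end{lem}

\begin{proof}
Take $\xi\in H^m_c(U)$ with $\zeta(\xi)=1$, and a small $r$. Let $\{x_i\}$ be a maximal $r$-separated set. Let $\mathcal N$ be the nerve of the balls $\Ball(x_i,2r)$, realized in $\ell^2$ with the unit vectors as vertices. By Lemma~\ref{lem:ramsey} its dimension is at most $C$. So the partition of unity proportional to $(2r-d(x_i,\cdot))_+$ defines a $C/r$-Lipschitz map $\varphi:X\to\mathcal N$. For small $r$, the definition of \v{C}ech cohomology shows that the image of $\xi$ in $H^m_c(X)$ is the pull-back of a simplicial cocycle, supported on finitely many $m$-simplices whose vertices satisfy $\Ball(x_i,2r)\subseteq U$.

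We push $\varphi$ into the $m$-skeleton, keeping each value in its original simplex. Suppose that the current map is $L/r$-Lipschitz and takes values in the $k$-skeleton, where $k>m$. For a $k$-simplex $\sigma$, the preimage $Y$ of its interior lies in one of the balls $\Ball(x_i,2r)$. We claim that the concentric half-size copy of $\sigma$ contains a point at distance at least $t=t(m,L)$ from $\varphi(Y)$, provided $\delta\le\delta(m,L)$.

Suppose not. Compose $\varphi$ with a projection of $\sigma$ to $\R^m$, rescale, and apply Lemma~\ref{lem:stab}. For any given $\eps$, and for $t\le\eps$ and $\delta$ small enough, we obtain an $\eps r$-isometry of $Y$ into $\R^m$. Then $\varphi(Y)$ is covered by $C\eps^{-m}$ balls of radius $CL\eps$. Since $k>m$, for $\eps=\eps(m,L)$ small it cannot be $t$-dense in the half-size simplex. This proves the claim.

Project radially from these points to the boundaries of the $k$-simplices. After at most $C$ such steps we obtain a $C/r$-Lipschitz map $\varphi'$ into the $m$-skeleton, properly homotopic to $\varphi$. On the $m$-skeleton our cocycle is a sum of cocycles of single simplices. So for one of these simplices $\sigma$, with a vertex $x_i$, the composition of $\varphi'$ with the collapse onto $\sigma/\partial\sigma\cong S^m$ has degree $1$. Realize $\sigma/\partial\sigma$ as a round sphere of radius $cr$ in $\R^{m+1}$, with the base point at the origin. This gives a test map for $\Ball(x_i,2r)$ which winds once around a ball of radius $cr$.
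\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:reif}]
Let $x\in X$ and $r\le R/12$. Lemma~\ref{lem:first} gives $x'\in\Ball(x,r/2)$ and $r'\le r/12$ with $\Lk(x',r')\ge b$. For small $\delta$ we may apply Corollary~\ref{cor:growth} repeatedly, with $Z=\emptyset$ and the constant $\min\{b,c_0\}$. We obtain $\Lk(x',6^jr')\ge c_0$ for the integer $j$ such that $r/12<6^jr'\le r/2$. By~\eqref{eq:mono},
\begin{equation}\label{eq:c1}
  \Lk(x,r)\ge c_1:=12^{-m-1}c_0\,.
\end{equation}
One more application of Corollary~\ref{cor:growth} shows that $X$ is $\eps$-flat in $\Ball(x,6r)$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:DV}]
Let $T\in\Sigma^{m+2}$ have diameter $\rho<R$. Its Gram matrix is the sum of a matrix of rank at most $m$ and norm at most $C\rho^2$, and a matrix of norm at most $C\delta_m^2\rho^2$. Hence $\K(T)\le C\delta_m/\rho$, and~\eqref{eq:c1} holds for all radii less than $R/12$.

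Fix $x$ and $r<R$. Let $P$ be a plane realizing $\beta=\beta(x,r)$, and let $F$ be the orthogonal projection onto $P$. It is a $2\beta r$-isometry on $\Sigma\cap\Ball(x,r)$. Lemma~\ref{lem:growth} gives $\deg(F,\Sigma\cap\Ball(x,r/2),x)=1$, and by excision the same holds on $\Sigma\cap\Ball(x,r)$. The image of the boundary avoids the open disc of radius $r\sqrt{1-\beta^2}$ about $x$. So above each point of this disc there is a point of $\Sigma\cap\Ball(x,r)$, at height at most $\beta r$. Since $1-\sqrt{1-\beta^2}\le\beta^2$, every point of $P\cap B$ is within $r(\beta^2+\beta^4)^{1/2}\le(1+\beta^2/2)\beta r$ of $\Sigma\cap B$. The other deviation is at most $\beta r$.
\end{proof}

\section{Uniform Ahlfors regularity -- the proof of Theorem~\ref{thm:ahl}}\label{sec:ahl}

In this section and the next, $X$ and $E$ are as in Theorem~\ref{thm:ahl}. Dividing the metric by $r$ multiplies the energy by $r^\lambda$. The function $\K_l$ is lower semicontinuous, hence Borel.

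\subsection{Thick and thin points}

\begin{lem}\label{lem:thick}
For $\eta,A\in(0,1)$ there is $\eps=\eps(m,l,p,\eta,A)>0$ such that if $Er^\lambda\le\eps$, then each ball $\Ball(x,r)$ is a disjoint union $G\cup Z$ with
\[
  \mu(Z)\le\eta r^m\qquad\text{and}\qquad|\CM|\le\eta r^{2m+2}\ \text{ on }G^{m+2}\,.
\]
If $\mu(\Ball(y,\rho))\ge A\rho^m$ for all $y\in X$ and $\rho\le r$, then $Z=\emptyset$.
\end{lem}

\begin{proof}
Let $r=1$. We choose $t$ small, then $\tau\le At^m$ small, and finally $\eps$. Put
\[
  G=\{y\in\Ball(x,1):\mu(\Ball(y,t))\ge\tau\}\,,\qquad Z=\Ball(x,1)\setminus G\,.
\]
The last assertion is then clear. Given $y_0,\dots,y_{m+1}\in G$, there are $y_i'\in\Ball(y_i,t)$ for $i<l$ such that $\K_l(y_0',\dots,y_{l-1}')^p\le\eps\tau^{-l}$. Hence
\[
  |\CM(y_0,\dots,y_{m+1})|\le Ct+C(\eps\tau^{-l})^{2/p}\le\eta\,.
\]

Suppose that $\mu(Z)>\eta$. Draw $N=N(m,t)$ independent points from $Z$, each distributed according to the normalized measure $\mu$. The probability that two of them are less than $t$ apart is at most $N^2\tau/\eta$. For $\kappa>0$, the probability that $\K_l>\kappa$ on some $l$ of them is at most $N^l\eps\kappa^{-p}\eta^{-l}$. So for any given $\kappa$, and for $\tau$ and $\eps$ small, there are $N$ points which are $t$-separated and on which $|\CM|\le C\kappa^2$. For $\kappa=\kappa(m,t)$ small this contradicts Lemma~\ref{lem:ramsey}.
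\end{proof}

\subsection{Finding a first ball}
We do not yet know that $X$ is doubling, so the proof of Lemma~\ref{lem:first} is not available. A weaker conclusion will be enough.

\begin{lem}\label{lem:start}
The points $x$ with $\limsup_{r\to0}\Lk(x,r)>0$ are dense in $X$.
\end{lem}

\begin{proof}
Suppose that $\Lk(x,r)\to0$ for every $x$ in a non-empty open set $U_0$. Since $\HM^{m+1}(X)=0$, the topological dimension of $X$ is at most $m$. Thus every class in $H^m_c(U_0)$ lifts to an integral class. By Hopf's theorem it is induced by a map from the one-point compactification of $U_0$ to $S^m$ (see~\cite[Chapters VII and VIII]{HW}). Take a class on which $\zeta=1$, restrict the map to the preimage $U$ of a small cap, and approximate it uniformly by a Lipschitz map. After scaling we have an open set $U\subseteq U_0$ and a $1$-Lipschitz map $f:X\to\R^m$ with $|\Odd(f,U)|>0$.

For $x\in U$ and $r>0$ put $\chi=\min\{1,(2-2d(x,\cdot)/r)_+\}$. Then $\frac14\chi\cdot(f-f(x),r)$ is a test map for $\Ball(x,r)$. All but countably many spheres about $x$ are $\mu$-null, so~\eqref{eq:ray} and a change of variables give
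\[
  \int_{r/2}^{3r/4}\big|\Odd(f,\Ball(x,\rho))\big|\,d\rho\le C\,\Lk(x,r)\,r^{m+1}\,.
\]
At almost every $x$ the upper density of $\mu$ is at least $2^{-m}$ by~\cite[2.10.19]{Fed}. Fix $\eps>0$. It follows that almost every $x\in U$ is the centre of arbitrarily small balls $\Ball(x,\rho)$ such that
\[
  \mu(\Ball(x,\rho))\ge c\rho^m\,,\qquad\mu(\{d(x,\cdot)=\rho\})=0\,,\qquad\big|\Odd(f,\Ball(x,\rho))\big|\le\eps\rho^m\,.
\]
Vitali's covering lemma~\cite[2.8.6]{Fed} gives a sequence of such balls $B_i$ in $U$, with radii $\rho_i$ and disjoint closures, such that for every $j$ the closures of $B_1,\dots,B_j$ and the fivefold enlargements of the remaining ones cover almost all of $U$. Since $\sum\rho_i^m\le C\mu(X)<\infty$, the balls $B_i$ themselves cover almost all of $U$. By additivity of the degree,
\[
  |\Odd(f,U)|\le\sum_{i\le j}|\Odd(f,B_i)|+C\mu\Big(U\setminus\bigcup_{i\le j}B_i\Big)\,.
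\]
Letting $j\to\infty$ gives $|\Odd(f,U)|\le C\eps\mu(X)$. As $\eps$ is arbitrary, this is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:ahl}]
Let $x'$ be one of the points given by Lemma~\ref{lem:start}. There are $b>0$, depending on $x'$, and arbitrarily small radii $r'$ with $\Lk(x',r')\ge b$. If $r'$ is small enough, Lemma~\ref{lem:thick} and Corollary~\ref{cor:growth} give $\Lk(x',6r')\ge c_0$. From now on we apply them with $c_0$ in place of $b$. This yields $\Lk(x',6^jr')\ge c_0$ for all $j\ge1$ with $6^jr'\le cE^{-1/\lambda}$, where $c$ no longer depends on $x'$. Since the points $x'$ are dense, \eqref{eq:mono} gives
\begin{equation}\label{eq:linked}
  \forall x\in X\ \ \forall r\le cE^{-1/\lambda}\qquad\Lk(x,r)\ge c_1\,.
\end{equation}
The lower bound on the measure follows from~\eqref{eq:iso}. Consequently $Z=\emptyset$ in Lemma~\ref{lem:thick}, and Corollary~\ref{cor:growth} gives the flatness.
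\end{proof}

\section{Uniform estimates on the local charts}\label{sec:charts}

Here we prove Theorem~\ref{thm:charts}. We first select nets on which the distances are Euclidean with an error controlled by the energy. Then we glue the corresponding charts by cubic polynomials. Cubic accuracy makes the error inherited from the previous scale decay faster than $r^2$, which is what the estimate of two derivatives of $g$ requires.

We fix a large $L=L(m)$, then a large $\Lambda$, and finally a small $c_*$, and we put
\[
  r_k=c_*E^{-1/\lambda}\Lambda^{-k}\,,\qquad k\ge0\,.
\]
Constants denoted by $C$, and those implicit in $O(\cdot)$, do not depend on $\Lambda$. Those denoted by $C_\Lambda$ may. By Theorem~\ref{thm:ahl} there is a decreasing sequence $\eps_k\to0$, with $\eps_k\ge(Er_k^\lambda)^{1/q}$, such that $X$ is $\eps_k$-flat in all balls of radius at most $100Lr_k$. By the choice of $c_*$ we make $C_\Lambda\eps_0$ as small as needed. In particular, separated sets at these scales obey the Euclidean packing bounds.

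\subsection{Nets and approximate charts}

\begin{lem}\label{lem:nets}
There are sets $Y_k\subseteq X$ which are $r_k/8$-separated and $r_k/2$-dense, and numbers $\alpha_Q\ge0$ for $Q\in Y_k$, with the following properties.
\begin{enumerate}
\item[(a)] $|\CM(T)|\le C\alpha_Qr_k^{2m+2}$ for every $(m+2)$-tuple $T$ in $(Y_k\cup Y_{k+1})\cap\Ball(Q,10Lr_k)$ whose first two entries belong to $Y_k$.
\item[(b)] The numbers $e_k=r_k^{-s}\big(\sum_{Q\in Y_k}\alpha_Q^q\,r_k^m\big)^{1/q}$ satisfy
\[
  \sum_ke_k^q\le C_\Lambda E\quad\text{if }l\ge2\,,\qquad\sup_ke_k^q\le C_\Lambda E\quad\text{if }l=1\,.
\]
\end{enumerate}
In particular $\alpha_Q\le C_\Lambda(Er_k^\lambda)^{1/q}$.
\end{lem}

\begin{proof}
For each $k$ take a maximal $r_k/4$-separated set. We form $Y_k$ by choosing one point in the ball of radius $r_k/16$ about each of its elements. These balls are disjoint and have measure at least $cr_k^m$. Points of different generations are regarded as distinct objects.

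For $Q\in Y_k$ let $\kappa_Q$ be the maximum of $\K_l$ over the $l$-tuples of distinct elements of $(Y_k\cup Y_{k+1})\cap\Ball(Q,10Lr_k)$ whose first $\min\{l,2\}$ entries are in $Y_k$. Put $\alpha_Q=(r_k\kappa_Q)^2$. Then (a) holds. Since $sq=p-m(l-1)$, we have $e_k^q=\sum_Qr_k^{ml}\kappa_Q^p$.

If $l=1$, choose in each ball a point at which $\K_1^p$ does not exceed its mean value. If $l\ge2$, choose all the points independently at random, according to the normalized measure $\mu$. Then the expectation of $e_k^q$ is at most $C_\Lambda$ times the integral of $\K_l^p$ over the tuples with $r_k/8\le d(x_0,x_1)\le50Lr_k$. Each tuple occurs for at most $C$ values of $k$. So the expectation of $\sum e_k^q$ is at most $C_\Lambda E$, and some choice satisfies~(b).
\end{proof}

\begin{lem}\label{lem:local}
For $Q\in Y_k$ there is a $C\eps_kr_k$-isometry $f_Q:\Ball(Q,100r_k)\to\R^m$ such that
\[
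  \big|d(y,z)^2-|f_Q(y)-f_Q(z)|^2\big|\le C\alpha_Qr_k^2\qquad\text{for }y,z\in(Y_k\cup Y_{k+1})\cap\Ball(Q,100r_k)\,.
\]
\end{lem}

\begin{proof}
Write $r=r_k$. Let $F$ be the map given by flatness in $\Ball(Q,10Lr)$, with $F(Q)=0$, and let $\mathbf e_1,\dots,\mathbf e_m$ be the standard basis. Choose $\sigma=(x_0,\dots,x_m)$ in $Y_k$ so that $F(x_0)$ is within $r$ of $-Lr\mathbf e_m$, and $F(x_j)$ is within $r$ of $Lr(\mathbf e_j-\mathbf e_m)$. We use the notation of Section~\ref{sec:cm}.

The products $\langle y,z\rangle$ differ from those of the images under $F$ by at most $C\eps_kr^2$. So for $L$ large, $\Gamma$ is positive definite with eigenvalues comparable to $r^2$. On $\Ball(Q,100r)$ we have $\frac12\le v\le2$ and $|S|\le C\eps_kr^2$. There the map $f_Q=\Gamma^{-1/2}f$ agrees with $F$ up to an isometry of $\R^m$ and an error $C\eps_kr$.

For net points $y,z$, Lemma~\ref{lem:nets}(a) applies to $(\sigma,y)$ and, because $m\ge2$, to $(\sigma',y,z)$. By~\eqref{eq:schur} we get $|S(y,y)|+|S(z,z)|\le C\alpha_Qr^2$. Then~\eqref{eq:facet} gives
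\[
  |S(y,z)|\cdot\big|2\CM(\sigma)v(y)v(z)+\CM(\sigma')S(y,z)\big|\le C\alpha_Qr^{2m+2}\,.
\]
The second factor is at least $cr^{2m}$. Hence $|S(y,z)|\le C\alpha_Qr^2$, and~\eqref{eq:schur} finishes the proof.
\end{proof}

Fix $x\in X$ and $Q_0\in Y_0$ with $d(x,Q_0)\le r_0/2$. Put
\[
  \Q_0=\{Q_0\}\,,\qquad\Q_k=Y_k\cap\Ball(Q_0,r_0+2r_k)\quad\text{for }k\ge1\,.
\]
The \emph{parent} of $R\in\Q_1$ is $Q_0$. For $k\ge1$ the parent of $R\in\Q_{k+1}$ is a nearest point of $Y_k$; it belongs to $\Q_k$. Two points of $\Q_k$ are \emph{neighbours} if their distance is at most $10r_k$. For $Q\in\Q_k$ let $\alpha_Q^*$ be the largest of the numbers $\alpha_R$ with $R\in(Y_k\cup Y_{k+1})\cap\Ball(Q,100r_k)$.

We use the following elementary fact, proved by computing coordinates from the distances to the vertices of a simplex. Suppose that two maps into $\R^m$ give the same squared distances up to $tr^2$, on a set of diameter at most $Cr$, and that the image of one of them contains the vertices of an $m$-simplex with heights at least $cr$. Then the maps differ by an isometry of $\R^m$, up to an error $Ctr$. By flatness, $Y_k$ contains such a simplex, with $r=r_k$, in every ball of radius $10r_k$.

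Consequently we may compose the maps $f_R$ with isometries, one generation after another, so that for $R\in\Q_{k+1}$ with parent $Q$
\begin{equation}\label{eq:child}
  |f_R-f_Q|\le C_\Lambda\alpha_Q^*r_k\qquad\text{on }Y_{k+1}\cap\Ball(R,100r_{k+1})\,.
\end{equation}
Likewise, for neighbours $Q,Q'\in\Q_k$ there are isometries $I_{QQ'}$ of $\R^m$, with $I_{QQ}=\Id$, such that
\begin{equation}\label{eq:neigh}
  |f_Q-I_{QQ'}f_{Q'}|\le C(\alpha_Q+\alpha_{Q'})r_k\qquad\text{on }(Y_k\cup Y_{k+1})\cap\Ball(Q,50r_k)\,.
\end{equation}
Both differences are at most $C_\Lambda\eps_kr_k$ on the whole of the balls indicated. Comparing values on a simplex of net points, we get
\begin{equation}\label{eq:cocycle}
  |I_{QQ'}I_{Q'Q''}-I_{QQ''}|\le C\alpha_Q^*r_k\,,\qquad|I_{RR'}-I_{QQ'}|\le C_\Lambda\alpha_Q^*r_k\,.
\end{equation}
In the first estimate $Q,Q',Q''$ are mutual neighbours, and it holds within $100r_k$ of $f_{Q''}(Q'')$. In the second, $R,R'$ are neighbours with parents $Q,Q'$, and it holds within $100r_k$ of $f_{Q'}(Q')$.

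\subsection{Gluing the charts}
For $Q\in\Q_k$ we shall construct a point $a_Q\in\R^m$ and a polynomial map $P_Q:\R^m\to\R^m$ of degree at most $3$, with $P_Q(a_Q)=f_Q(Q)$. It converts the final coordinates into those of $f_Q$. We measure the mismatch by
\[
  \omega_Q=r_k^{-1}\max_{Q'}\ \sup_{\Ball(a_Q,r_k)}|I_{QQ'}P_{Q'}-P_Q|\,,
\]
where $Q'$ runs over the neighbours of $Q$. Since the degree is bounded, $\omega_Q$ also controls the scaled derivatives of these differences on $\Ball(a_Q,100r_k)$.

\begin{lem}\label{lem:glue}
The points $a_Q$ and the maps $P_Q$ can be chosen so that for all $k$ and all $Q,Q'\in\Q_k$
\begin{enumerate}
\item[(a)] $|DP_Q-\Id|\le C_\Lambda\eps_0$ on $\Ball(a_Q,20r_k)$;
\item[(b)] $\big||a_Q-a_{Q'}|-d(Q,Q')\big|\le C_\Lambda\eps_0\,d(Q,Q')$;
\item[(c)] $\omega_Q\le C_\Lambda(Er_k^\lambda)^{1/q}$.
\end{enumerate}
Moreover, the numbers $b_k=r_k^{-s}\big(\sum_{Q\in\Q_k}\omega_Q^q\,r_k^m\big)^{1/q}$ satisfy the same bounds as the numbers $e_k$ in Lemma~\ref{lem:nets}(b).
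\end{lem}

\begin{proof}
Let $P_{Q_0}=\Id$ and $a_{Q_0}=f_{Q_0}(Q_0)$. Suppose that the generations up to $k$ have been constructed. Take bump functions equal to $1$ on $\Ball(a_Q,3r_k)$ and supported in $\Ball(a_Q,4r_k)$, for $Q\in\Q_k$, and divide them by their sum. By (b) we obtain a partition of unity $\{\vartheta_Q\}$ on the union of the balls $\Ball(a_Q,3r_k)$, with $|D^j\vartheta_Q|\le Cr_k^{-j}$ for $j\le4$. Only neighbours of $Q$ contribute on $\Ball(a_Q,3r_k)$. On this ball put
\[
  H_Q=\sum_{Q'}\vartheta_{Q'}\,I_{QQ'}P_{Q'}\,.
\]
The definition of $\omega_Q$ and the first estimate in~\eqref{eq:cocycle} give
\begin{equation}\label{eq:H}
  r_k^{j-1}|D^j(H_Q-P_Q)|\le C\omega_Q\quad(0\le j\le4)\,,\qquad|H_Q-I_{QQ'}H_{Q'}|\le C\alpha_Q^*r_k\,,
\end{equation}
the latter on the common domain of $H_Q$ and $H_{Q'}$.

Let $R\in\Q_{k+1}$ have parent $Q$. Then $d(R,Q)\le2r_k$, and $H_Q$ is $C^1$-close to a translation. So there is a unique $a_R\in\Ball(a_Q,\frac52r_k)$ with $H_Q(a_R)=f_R(R)$. Let $P_R$ be the Taylor polynomial of degree $3$ of $H_Q$ at $a_R$. Since $D^4P_Q=0$, \eqref{eq:H} gives
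\begin{equation}\label{eq:taylor}
  r_{k+1}^{j-1}|D^j(P_R-H_Q)|\le C\Lambda^{-3}\omega_Q\qquad\text{on }\Ball(a_R,20r_{k+1})\,,\quad0\le j\le3\,.
\end{equation}
In particular $|DP_R-DP_Q|\le C\omega_Q$ there. Summing over the ancestors of $R$ and using (c), we obtain~(a).

To prove (b), put $u_Q=P_Q^{-1}\circ f_Q$ on $\Ball(Q,4r_j)$ for $Q\in\Q_j$, using the inverse of $P_Q$ on $\Ball(a_Q,20r_j)$. Then $u_Q(Q)=a_Q$. Let $Q\in\Q_j$ with $j\le k$. Suppose that $Q'$ is a child of $Q$, or a point of $\Q_j$ within $4r_j$ of $Q$. By the remark after~\eqref{eq:neigh}, together with (c), \eqref{eq:H} and~\eqref{eq:taylor}, we have $|u_Q-u_{Q'}|\le C_\Lambda\eps_jr_j$ on the common domain. Summing along a line of ancestors gives
\[
  |a_R-u_Q(R)|\le C_\Lambda\eps_jr_j\qquad\text{if $Q\in\Q_j$ is an ancestor of }R\in\Q_{k+1}\,.
\]
Now let $R,R'\in\Q_{k+1}$ and $j\le k$, and assume that $j=0$ or $d(R,R')\le2r_j$. The ancestors $Q,Q'\in\Q_j$ of $R,R'$ are equal or within $4r_j$ of each other. Hence $|a_{R'}-u_Q(R')|\le C_\Lambda\eps_jr_j$ as well, and
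\begin{equation}\label{eq:dist}
  \big||P_Q(a_R)-P_Q(a_{R'})|-d(R,R')\big|\le C_\Lambda\eps_jr_j\,.
\end{equation}
For $R\ne R'$ we can choose such a $j$ with $d(R,R')\ge r_{j+1}/8$. Then (b) follows from~(a).

Finally, let $R,R'$ be neighbours with parents $Q,Q'$. On $\Ball(a_R,r_{k+1})$ we write $I_{RR'}P_{R'}-P_R$ as
\[
  \big(I_{RR'}P_{R'}-I_{RR'}H_{Q'}\big)+\big(I_{RR'}-I_{QQ'}\big)H_{Q'}+\big(I_{QQ'}H_{Q'}-H_Q\big)+\big(H_Q-P_R\big)\,.
\]
By~\eqref{eq:cocycle}, \eqref{eq:H} and~\eqref{eq:taylor},
\begin{equation}\label{eq:rec}
  \omega_R\le C\Lambda^{-3}\max_{Q'}\omega_{Q'}+C_\Lambda\alpha_Q^*\,,
\end{equation}
where $Q'$ runs over the neighbours of $Q$. Each $Q$ has at most $C$ neighbours and $C\Lambda^m$ children, so
\[
  b_{k+1}\le C\Lambda^{s-3}b_k+C_\Lambda(e_k+e_{k+1})\,.
\]
We now fix $\Lambda$ so that $C/\Lambda\le\frac12$ for the constants $C$ in the last two inequalities. Since $\lambda/q<2$, \eqref{eq:rec} gives (c) with a constant independent of $k$. The constants in (a) and (b) are then independent of $k$ too, so the induction closes for $c_*$ small. Since $s\le2$, we also get $b_{k+1}\le\frac12b_k+C_\Lambda(e_k+e_{k+1})$, which proves the last assertion.
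\end{proof}

\subsection{The proof of Theorem~\ref{thm:charts}}

\begin{proof}
We rescale so that $r_0=1$, which makes $E=c_*^\lambda$ small. As $\Lambda$ is now fixed, we no longer indicate the dependence on it.

For $y\in\Ball(Q_0,1)$ let $R_k\in\Q_k$ be a point nearest to $y$. The points $a_{R_k}$ form a Cauchy sequence, and we call its limit $u(y)$. By Lemma~\ref{lem:glue}(b), the map $u$ is $(1+C\eps_0)$-bilipschitz. Extend it to $X$ by~\eqref{eq:ext}. By~\eqref{eq:linked} and Lemma~\ref{lem:growth} it has degree $1$ on $\Ball(Q_0,1)$. So the image of this ball contains $\Omega=\Ball(u(Q_0),9/10)$. Every point of $\Omega$ lies within $r_k$ of some $a_Q$ with $Q\in\Q_k$. On $\Omega$ we define smooth metrics
\[
  g_k=\sum_{Q\in\Q_k}\vartheta_Q\,\gamma_Q\,,\qquad\text{where }\gamma_Q=(DP_Q)^tDP_Q\,.
\]
Thus $g_0=\Id$. Each $\gamma_Q$ is flat, and it does not change if $P_Q$ is composed with an isometry. Hence $r_k^j|D^j(g_k-\gamma_Q)|\le C\omega_Q$ on $\Omega\cap\Ball(a_Q,3r_k)$ for $j\le2$. Combining this with~\eqref{eq:H} and~\eqref{eq:taylor}, we get
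\begin{equation}\label{eq:gk}
  \begin{aligned}
  |\mathrm{Rm}(g_k)|&\le C\omega_Qr_k^{-2}&&\text{on }\Omega\cap\Ball(a_Q,3r_k)\,,\\
  r_k^j|D^j(g_{k+1}-g_k)|&\le C(\omega_Q+\omega_R)&&\text{on }\Omega\cap\Ball(a_R,3r_{k+1})\,,\quad j\le2\,,
  \end{aligned}
\end{equation}
where $Q$ is the parent of $R$. Fix $0<\gamma<\min\{1,\lambda/q\}$. By Lemma~\ref{lem:glue}(c), the metrics $g_k$ converge in $C^\gamma(\Omega)$ to a metric $g$, and $\|g_k-\Id\|_{C^\gamma}\le CE^{1/q}$.

Next we compare $d$ with $g$. Let $r_{j+1}\le d(y,z)<r_j$ with $j\ge1$. Passing to the limit in~\eqref{eq:dist}, we find $Q\in\Q_j$ with $d(y,Q)\le r_j$ such that
\[
  |P_Q(u(y))-P_Q(u(z))|=(1+O(\eps_j))\,d(y,z)\,.
\]
By~\eqref{eq:H} and~\eqref{eq:taylor}, on $\Ball(a_Q,20r_j)$ we have $r_j|D^2P_Q|\le C\sum_{i<j}\Lambda^{i-j}\eps_i$, which tends to $0$. Also $\gamma_Q(u(y))-g(u(y))\to0$ uniformly as $j\to\infty$. This proves the limit relation of the theorem.

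Suppose that $l\ge2$, so $0<s<2$. By~\eqref{eq:gk},
\[
  \|g_{k+1}-g_k\|_{L^q(\Omega)}+r_k^2\|g_{k+1}-g_k\|_{W^{2,q}(\Omega)}\le Cr_k^s(b_k+b_{k+1})\,,\qquad\sum_kb_k^q\le CE\,.
\]
By the $J$-method of real interpolation, $g-\Id$ belongs to $(L^q,W^{2,q})_{s/2,q}=B^s_{q,q}(\Omega)$, with norm at most $CE^{1/q}$.

Suppose that $l=1$, so $s=2$. Then~\eqref{eq:gk} gives $\|\mathrm{Rm}(g_k)\|_{L^q(\Omega)}\le Cb_k\le C$, and we pass to harmonic coordinates in the usual way (cf.~\cite{And}). Let $h_k$ be the $g_k$-harmonic map of $\Ball(u(x),1/4)$ to $\R^m$ which equals the identity on the boundary. By the Schauder estimates it is $C^{1,\gamma}$-close to the identity. In these coordinates the metric $\tilde g_k$ is smooth, uniformly close to $\Id$, and satisfies
\[
  \tilde g_k^{ij}\partial_i\partial_j\tilde g_k=-2\,\mathrm{Ric}(\tilde g_k)+O(|D\tilde g_k|^2)\,.
\]
We apply the Calder\'on--Zygmund estimate on nested balls. The quadratic term is absorbed by means of the inequality $\|D\tilde g_k\|_{L^{2q}}^2\le C\|\tilde g_k-\Id\|_{L^\infty}\|\tilde g_k-\Id\|_{W^{2,q}}$. This bounds $\tilde g_k$ in $W^{2,q}(\Ball(u(x),1/8))$, uniformly in $k$. A subsequence of $h_k$ converges in $C^1$ to a diffeomorphism $h$. We replace $u$ by $h\circ u$ and $g$ by $h_*g\in W^{2,q}$.

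In both cases it remains to translate $u(x)$ to the origin and to restrict $u$ to the preimage of the ball of radius $R_0=r_0/10$.
\end{proof}

\section{The energy of Riemannian manifolds -- the proof of Theorem~\ref{thm:main}}\label{sec:converse}

In this section constants may depend on the manifold. Let $g$ be a continuous Riemannian metric in a coordinate patch, and let $d$ be its distance. We put
\[
  \varpi(x,r)=\inf_A\Big(\sup_{\Ball(x,r)}|g-A|+r^2|DA|^2\Big)\,,
\]
where the ball is Euclidean and $A$ runs over the affine functions with values in the symmetric matrices.

\begin{lem}\label{lem:upper}
If $T=(x_0,\dots,x_{m+1})$ lies in a fixed compact part of the patch and has small diameter $r>0$, then $\K(T)^2\le C\varpi(x_0,Cr)/r^2$.
\end{lem}

\begin{proof}
Since $\K\le C/r$, we may assume that $\varpi=\varpi(x_0,Cr)$ is small. Take $A$ which realizes the infimum, and let $\Gamma^k_{ij}$ be its Christoffel symbols at $x_0$. The map
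\[
  y\mapsto y+\tfrac12\sum_{i,j}\Gamma_{ij}^{\,\bullet}\,(y-x_0)^i(y-x_0)^j
\]
pulls the constant metric $A(x_0)$ back to $A+O(r^2|DA|^2)=g+O(\varpi)$ on $\Ball(x_0,Cr)$. Almost shortest curves between points of $T$ stay in this ball. So the distances in $T$ agree, up to factors $1+O(\varpi)$, with those of $m+2$ points of a Euclidean $m$-space. The determinant of the latter vanishes. Hence $|\CM(T)|\le C\varpi r^{2m+2}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Assume (i). The charts of Theorem~\ref{thm:charts} preserve the lengths of curves. As $X$ is a length space, they are local isometries, and (ii) follows.

Assume (ii). Then $X$ is a closed manifold of finite measure, and in particular an $m$-cycle. The curvature $\K$ is bounded on tuples whose diameter is bounded below. So it is enough to estimate the contribution of small tuples in one patch. We may suppose that $g-\Id\in W^{s,q}(\R^m)$.

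Let $l=1$, and fix $t$ with $m/2<t<q$. Let $A$ be the affine function such that $g-A$ and $Dg-DA$ have mean zero on $\Ball(x,r)$. The Sobolev--Poincar\'e inequality gives
\[
  \sup_r\frac{\varpi(x,r)}{r^2}\le C\,M(|D^2g|^t)(x)^{1/t}+M(|Dg|)(x)^2\,,
\]
where $M$ is the Hardy--Littlewood maximal operator. Since $q>m/2$, we have $Dg\in L^{2q}$. So the right-hand side is in $L^q$, and $\K_1\in L^p$ by Lemma~\ref{lem:upper}.

Let $l\ge2$. By Lemma~\ref{lem:upper},
\[
  \K_l(x_0,\dots,x_{l-1})^p\le C+C\sum_j\big(4^j\varpi(x_0,2^{-j})\big)^q\,,
\]
where the sum is over those $j\ge0$ for which $\diam(x_0,\dots,x_{l-1})\le2^{-j}$. Integrating in $x_1,\dots,x_{l-1}$ produces the factor $2^{-jm(l-1)}$. As $2q-m(l-1)=sq$, it remains to show that
\begin{equation}\label{eq:besov}
  \sum_{j\ge0}2^{jsq}\int\varpi(x,2^{-j})^q\,dx<\infty\,.
\end{equation}
Let $\mathrm{osc}_i(x,r)$ be the error of the best uniform approximation of $g$ on $\Ball(x,r)$ by polynomials of degree at most $i$. Taking for $A$ the best affine approximation, we see that $\varpi\le\mathrm{osc}_1+C\,\mathrm{osc}_0^2$. By~\cite[Theorem~3.5.1]{Tri}, if $g-\Id\in B^{s'}_{q',q'}$ with $m/q'<s'<i+1$, then
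\[
  \sum_{j\ge0}2^{js'q'}\int\mathrm{osc}_i(x,2^{-j})^{q'}\,dx<\infty\,.
\]
We apply this with $(i,s',q')=(1,s,q)$ and with $(i,s',q')=(0,s/2,2q)$. The second choice is allowed because $B^s_{q,q}\cap L^\infty\subseteq B^{s/2}_{2q,2q}$, as one sees by applying H\"older's inequality to each Littlewood--Paley block. This proves~\eqref{eq:besov}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:finite}]
The transition maps between the charts of Theorem~\ref{thm:charts} are local isometries of $C^\gamma$ Riemannian metrics. By~\cite{Tay} they are of class $C^{1,\gamma}$, so they define a differentiable structure. The charts have radius $R_0$, and the metrics are bounded in $C^\gamma$ at this scale. By Theorem~\ref{thm:ahl}, at most $CV_0R_0^{-m}$ of the balls $\Ball(x,R_0/4)$ suffice to cover $X$. This bounds the number of components and their intrinsic diameters. Closed connected Riemannian manifolds with bounded diameter and bounded $C^\gamma$ norm at a fixed scale form finitely many diffeomorphism types, by the convergence theorem in~\cite[Section~11.3]{Pet}.
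\end{proof}

\end{document}
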